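\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[left=30mm,right=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\depth}{depth}

\title{Random quotients of biautomatic groups are biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic biautomatic group. We show that the quotient of $G$ by exponentially many random relators, at a small positive density, is infinite and biautomatic with probability tending to one. This follows from a small cancellation theorem over biautomatic groups in which both the pieces and the contraction constants of the relators may be a fixed fraction of their length.
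\end{abstract}

\maketitle

\section*{Introduction}

A group is biautomatic if it has a regular normal form which is stable under multiplication by a generator on either side \cite{ECHLPT}. Such a group has at most quadratic Dehn function \cite{ECHLPT} and solvable conjugacy problem \cite{GS:rational}. Examples include hyperbolic groups, cocompactly cubulated groups \cite{NR}, systolic groups \cite{JS}, Helly groups \cite{CCGHO} and Coxeter groups \cite{OP}.

A basic question about any notion of non-positive curvature is whether it survives adding random relations. Hyperbolicity survives at positive density, by work of Gromov \cite{Gromov} and Ollivier \cite{Ollivier}. Abbott, Berlyne, Mangioni, Ng and Rasmussen \cite{ABMNR} showed that acylindrical and hierarchical hyperbolicity pass to random quotients. In this paper we answer the question for biautomaticity at small positive density.

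\begin{thmintro}\label{intro:random}
Let $G$ be an acylindrically hyperbolic biautomatic group and let $\mu$ be a symmetric probability measure whose support is a finite generating set of $G$. There is $\delta>0$ such that the following holds for all large $n$. If $N\leq e^{\delta n}$ and $r_1,\dots,r_N$ are independent random elements with law $\mu^{*n}$, then with probability at least $1-e^{-\delta n}$ the group $G/\nc{r_1,\dots,r_N}$ is infinite and biautomatic.
\end{thmintro}

The theorem applies to every acylindrically hyperbolic group in the classes listed above. As far as we know, it is new already for right-angled Artin groups and a single relator.

There is also a deterministic version, for relators satisfying a small cancellation condition with pieces of linear size.

\begin{thmintro}\label{intro:morse}
Let $G$ be a biautomatic group with a finite generating set, let $Q\geq1$ and let $M$ be a Morse gauge. There are $R,\lambda,n_0>0$ such that the following holds. Let $r_1,\dots,r_N$ be words of length at least $n\geq n_0$, and let $\gamma_i$ be the bi-infinite path through $1$ labelled by the powers of $r_i$. Suppose that each $\gamma_i$ is an $M$-Morse $(Q,Q)$-quasi-geodesic, and that
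\[
\diam\big(\mc N_R(\gamma_i)\cap \mc N_R(g\gamma_j)\big)\leq\lambda n
\]
unless $i=j$ and $g\in\langle r_i\rangle$. Then $G/\nc{r_1,\dots,r_N}$ is biautomatic.
\end{thmintro}

Theorem \ref{intro:morse} does not imply Theorem \ref{intro:random}. At positive density, a relator can spend a definite fraction of its length in a flat, so the relators have no common Morse gauge. We deduce both theorems from the next one. Informally, a \emph{$\theta$-system} (Definition \ref{def:system}) is an invariant family of subsets of $G$ which are $\theta$-contracting for the normal form and whose projections to one another have diameter at most $\theta$. The essential point is that the hypothesis is linear in $\theta$, with a constant that does not depend on the system.

\begin{thmintro}\label{intro:main}
For every biautomatic structure on a group $G$ there is a constant $\Lambda\geq 10$ such that the following holds. Let $\mc Y$ be a $\theta$-system. Let $R_Y\leq\Stab(Y)$, for $Y\in\mc Y$, be finite index subgroups such that $gR_Yg^{-1}=R_{gY}$ for all $g\in G$ and
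\[
d(y,ry)\geq\Lambda\theta\qquad\text{for all } y\in Y,\ r\in R_Y\setminus\{1\}.
\]
Then $\bar G=G/\langle R_Y\mid Y\in\mc Y\rangle$ is biautomatic.
\end{thmintro}

We do not determine the largest possible density in Theorem \ref{intro:random}. In Theorem \ref{intro:morse}, pieces are compared with the shortest relator.

\subsection*{Construction of the normal form}
A natural way to travel in $\bar G$ is to follow a normal form of $G$ and to jump across each relator along which it runs for a long time. We call such a path a route. Two routes with nearby endpoints stay close, but they can drift out of step by a bounded amount at each relator, and these errors add up.

We remove the drift by charging a fixed price for every jump and keeping only the cheapest routes. If one cheapest route were far ahead of another, we could splice them into a cheaper one. Since normal forms need not be geodesics, we have to minimise over a restricted class of routes, and splicing might leave this class. The price is therefore chosen so that the cheapest routes satisfy the restrictions with room to spare.

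\subsection*{On earlier work}
Automatic structures for classical small cancellation groups were constructed by Gersten and Short \cite{GS:sc}. Mosher \cite{Mosher} treated central quotients of biautomatic groups. For relatively hyperbolic groups, biautomaticity can be inherited from the peripheral subgroups, by Rebbechi \cite{Rebbechi} and Antol\'in--Ciobanu \cite{AC}. We assume no relatively hyperbolic structure. The results of \cite{ABMNR} do not give biautomaticity, as hierarchically hyperbolic groups need not be biautomatic \cite{HV}.

Our proofs use several known ideas. Contraction with respect to a system of paths is due to Sisto \cite{Sisto:contracting}. Proposition \ref{prop:morse} is close to results of Dru\c tu, Spriano and Zbinden on quasi-consistent bicombings \cite{DSZ}; we give a direct proof of the form we need. We lift paths from $\bar G$ by the shortening technique of Dahmani, Hagen and Sisto \cite{DHS}, in the version of Clay and Mangahas \cite{CM}. Regularity of our normal form is proved by the falsification by fellow travellers argument of Neumann and Shapiro \cite{NS}. Chains of contracting segments along random paths appear in work of Choi \cite{Choi}, and the estimates \eqref{eq:spectral} play the role of the axioms in \cite{Ollivier}.

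\subsection*{Outline}
Section \ref{sec:prelim} collects facts about normal forms, contraction and projection complexes. In Section \ref{sec:construction} we construct the normal form of $\bar G$ and prove Theorem \ref{intro:main}. In Section \ref{sec:relators} we deduce Theorems \ref{intro:morse} and \ref{intro:random}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a biautomatic group with a finite symmetric generating set $A$ and word metric $d$. We write $\mc N_s$ for closed $s$-neighbourhoods and $B_s$ for the closed $s$-ball about $1$. A path $\alpha$ is a sequence of vertices $\alpha(0),\dots,\alpha(|\alpha|)$, extended to be constant after time $|\alpha|$. Its endpoints are $\alpha^-$ and $\alpha^+$. The subpath between times $a$ and $b$ is $\alpha[a,b]$; if $b<a$ this means the constant path at $\alpha(a)$. Two paths are \emph{$E$-close} if their lengths differ by at most $E$ and at every time they are at distance at most $E$.

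\subsection{Biautomatic structures}
A \emph{biautomatic structure} is a regular language $L$ which maps onto $G$ and has the following property. Any two paths labelled by words of $L$, whose initial points are at distance at most $1$ and whose terminal points are at distance at most $1$, are at uniformly bounded distance at every time. Existence does not depend on the finite generating alphabet, in which several letters may represent the same element. Moreover $L$ can be chosen to map bijectively onto $G$ \cite[Chapter 2]{ECHLPT}. We fix such an $L\subset A^*$.

A \emph{segment} is a path labelled by a subword of a word of $L$. Any two points are joined by a segment, and subpaths of segments are segments.

\begin{lemma}\label{lem:segments}
There is an integer $k\geq1$ such that any two segments $\alpha,\beta$ are $k(D+1)$-close, where $D=d(\alpha^-,\beta^-)+d(\alpha^+,\beta^+)$. The same holds for the reversed paths. In particular, $|\alpha|\leq k(d(\alpha^-,\alpha^+)+1)$.
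\end{lemma}

\begin{proof}
Fix an automaton for $L$. Suppose first that both paths are labelled by words of $L$ and that $D\leq1$. After the shorter one ends, the longer one stays in a ball of bounded size. If it went on for too long, it would visit some vertex twice in the same state. Deleting the loop would give a second word of $L$ for the same element, which is impossible. So the two paths are uniformly close, and the triangle inequality gives the statement for all $D$.

Every segment extends by a bounded number of edges at each end to a path labelled by a word of $L$, so the statement holds for segments. As lengths are controlled, it also holds for reversed paths after increasing $k$. For the last claim take $\beta$ constant.
\end{proof}

\subsection{Contracting systems}
If a segment $\alpha$ meets $Y\subset G$, let $s_Y$ and $t_Y$ be the first and last times at which it does so. We put $I_Y=I_Y(\alpha)=[s_Y,t_Y]$ and $|I_Y|=t_Y-s_Y$. If $\alpha$ misses $Y$, then $I_Y$ is empty and $|I_Y|=0$.

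\begin{defn}[Contracting]
A subset $Y\subset G$ with a map $\pi_Y:G\to Y$ is \emph{$\theta$-contracting} if every segment $\alpha$ satisfies the following.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} If $\alpha$ misses $Y$, then $d(\pi_Y(\alpha^-),\pi_Y(\alpha^+))\leq\theta$.
\item\label{C2} If $\alpha$ meets $Y$, then $d(\alpha(s_Y),\pi_Y(\alpha^-))\leq\theta$, $d(\alpha(t_Y),\pi_Y(\alpha^+))\leq\theta$ and $\alpha[s_Y,t_Y]\subset\mc N_\theta(Y)$.
\end{enumerate}
\end{defn}

For points or subsets $U,V$ of $G$ we write $d_Y(U,V)=\diam(\pi_Y(U)\cup\pi_Y(V))$.

\begin{defn}[$\theta$-system]\label{def:system}
Let $\theta\geq1$ be an integer. A \emph{$\theta$-system} is a $G$-invariant family $\mc Y$ of infinite $\theta$-contracting subsets such that
\begin{enumerate}
\item $G$ has finitely many orbits on $\mc Y$, and $\Stab(Y)$ has finitely many orbits on each $Y\in\mc Y$,
\item $\pi_{gY}(gx)=g\pi_Y(x)$ for all $g,x\in G$ and $Y\in\mc Y$,
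\item $\diam\pi_Y(Z)\leq\theta$ for all distinct $Y,Z\in\mc Y$.
\end{enumerate}
\end{defn}

By the first condition, each point of $G$ lies in the same finite number of members of $\mc Y$.

\textbf{Notation:} Until the end of Section \ref{sec:construction}, the constant implicit in $O(\cdot)$ depends only on $k$, and $x\approx y$ means $d(x,y)=O(\theta)$.

\begin{lemma}\label{lem:basic}
Let $Y,Z$ be distinct members of a $\theta$-system and let $\alpha$ be a segment.
\begin{enumerate}[label=(\alph*)]
\item $d_Y(\alpha^-,\alpha^+)\leq|I_Y|+2\theta$. Hence $d_Y(x,y)\leq k\,d(x,y)+O(\theta)$, and $\pi_Y(x)\approx x$ if $d(x,Y)=O(\theta)$.
\item The interval $I_Y\cap I_Z$ has length $O(\theta)$.
\item If $U$ is a point or a third member of the system, then $\min\{d_Y(U,Z),d_Z(U,Y)\}\leq4\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition and Lemma \ref{lem:segments}. Note that \ref{C2}, applied to a constant segment, gives $d(y,\pi_Y(y))\leq\theta$ for $y\in Y$.

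(b): If $t\in I_Y\cap I_Z$, then $\alpha(t)$ is within $\theta$ of both $Y$ and $Z$. By (a) it is within $O(\theta)$ of $\pi_Y(Z)$. Now apply Lemma \ref{lem:segments}.

(c): Let $x\in U$ and take a segment from $x$ which meets $Z$ only at its endpoint $p$. If it misses $Y$, then $d_Y(x,Z)\leq2\theta$. If it contains a point $q\in Y$, then both $\pi_Z(x)$ and $\pi_Z(q)$ are within $\theta$ of $p$, so $d_Z(x,Y)\leq3\theta$. Replacing $x$ by $U$ adds at most $\theta$.
\end{proof}

A \emph{chain} is a finite or bi-infinite sequence $(Y_i)$ in $\mc Y$ such that consecutive terms are distinct and $d_{Y_i}(Y_{i-1},Y_{i+1})>10\theta$ for every inner term $Y_i$. The first and last terms of a finite chain are allowed to be points of $G$.

\begin{lemma}\label{lem:chain}
Let $(Y_i)$ be a chain and let $Y_i\in\mc Y$. If $j<i$, then $Y_j\neq Y_i$ and $d_{Y_i}(Y_j,Y_{i-1})\leq4\theta$. If $j>i$, then $Y_j\neq Y_i$ and $d_{Y_i}(Y_j,Y_{i+1})\leq4\theta$.
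\end{lemma}

\begin{proof}
By symmetry assume $j<i$, and induct on $i-j$. The case $j=i-1$ is clear. Otherwise the inductive hypothesis gives $d_{Y_{i-1}}(Y_j,Y_i)>6\theta$. Hence $Y_j\neq Y_i$, and Lemma \ref{lem:basic}(c) applies.
\end{proof}

\subsection{Morse subsets}
A subset $W\subset G$ is \emph{$M$-Morse} if, for every $Q$, each $(Q,Q)$-quasi-geodesic with endpoints in $W$ lies in $\mc N_{M(Q)}(W)$. The function $M$ is a \emph{Morse gauge}.

\begin{prop}\label{prop:morse}
For every Morse gauge $M$ there are $\rho$ and $\theta_M$ such that, for every $M$-Morse subset $W$, the set $Y=\mc N_\rho(W)$ is $\theta_M$-contracting. One may take $\pi_Y(x)$ to be the first point in $Y$ of any segment from $x$ to $Y$.
\end{prop}

\begin{proof}
Let $c(x)$ be a point of $W$ closest to $x$, and let $\eta=1/(14k^2)$. Morse subsets are sublinearly contracting, with bounds depending only on the gauge \cite[Theorem 1.4]{ACGH}. So there is an integer $\rho=\rho(M,k)\geq 1$ such that $d(c(x),c(x'))\leq\eta\, d(x,W)$ whenever $d(x,W)\geq\max\{\rho,d(x,x')\}$.

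Let $\beta$ be a segment all of whose points are at distance at least $\rho$ from $W$. Subdivide it by advancing $d(x,W)$ edges from each subdivision point $x$, until it ends. This gives
\begin{equation}\label{eq:drift}
d(c(\beta^-),c(\beta^+))\leq\eta\,(|\beta|+d(\beta^+,W)).
\end{equation}
Together with Lemma \ref{lem:segments} we obtain
\begin{equation}\label{eq:height}
|\beta|\leq2k\,\big(d(\beta^-,W)+2d(\beta^+,W)+1\big).
\end{equation}
An \emph{entry point} for $x$ is the first point in $Y$ of a segment starting at $x$. An \emph{exit point} for $x$ is the last point in $Y$ of a segment ending at $x$. Below, ``bounded'' means bounded in terms of $k$ and $M$.

\emph{Entry points for $x$ are at bounded distance from each other.} We may assume $x\notin Y$. Let $\alpha,\alpha'$ be segments from $x$ which meet $Y$ only at their endpoints $p,p'$. Put $D=d(p,p')$, $\Delta=k(D+1)$ and $T=2k(\Delta+2\rho+1)$. Let $z,z'$ be the points of $\alpha,\alpha'$ at time $\max\{0,|\alpha|-T\}$. Either $z=z'$, or \eqref{eq:height} gives $d(z,W)\geq\Delta\geq d(z,z')$. In both cases $d(c(z),c(z'))\leq\eta(T+\rho)$. Applying \eqref{eq:drift} from $z$ to $p$ and from $z'$ to $p'$ yields
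\[
D\leq2\rho+\eta\,(3T+3\rho+\Delta).
\]
The coefficient of $D$ on the right is at most $7k^2\eta=1/2$, so $D$ is bounded. The same argument with reversed segments applies to exit points.

\emph{If a segment $\alpha$ from $x$ to $y$ misses $Y$, then an entry point $p$ for $x$ is at bounded distance from an exit point $q$ for $y$.} Let $\beta$ be a segment from $x$ which meets $Y$ only at its endpoint $p$. Choose segments $\alpha_i$ from $\beta(i)$ to $y$, with $\alpha_0=\alpha$. Let $i\geq1$ be minimal such that $\alpha_i$ meets $Y$, and let $[s,t]=I_Y(\alpha_i)$. Since $p$ is also an entry point for $\beta(i)$, the points $\alpha_i(s)$ and $\alpha_i(t)$ are at bounded distance from $p$ and $q$. The segment $\alpha_{i-1}[s,t]$ misses $Y$ and its endpoints are within $2k$ of these two points. By \eqref{eq:height} it has bounded length, so $d(p,q)$ is bounded.

Applying this to constant segments shows that the entry and exit points for any $x$ are at bounded distance. Conditions \ref{C1} and \ref{C2} follow, the last part of \ref{C2} by the Morse property.
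\end{proof}

Since $G$ acts freely on itself, these projections can be chosen equivariantly for any invariant family of $M$-Morse subsets. If $Y$ and $Y'$ are $\theta_M$-contracting, then segments between points of $Y'$ lie in $\mc N_{\theta_M}(Y')$. Therefore
\begin{equation}\label{eq:overlap}
\diam\pi_Y(Y')\leq2\theta_M+\diam\big(Y\cap\mc N_{\theta_M}(Y')\big).
\end{equation}

\subsection{Projection complexes}
Let $\mc Y$ be a $\theta$-system. Consider the set $\mc Y\sqcup G$ with the functions $d_Y$, where we set $d_x=0$ for $x\in G$. These satisfy the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF} with constant $4\theta$. Indeed, symmetry and the triangle inequality are clear, and the inequality on triples is Lemma \ref{lem:basic}(c). Finiteness holds because every $Y\neq U,V$ with $d_Y(U,V)>4\theta$ meets a fixed segment from $U$ to $V$.

\begin{thm}[{\cite[Section 3]{BBF}, see also \cite[Section 2.1]{CM}}]\label{thm:BBF}
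For every large enough $F$ there are a quasi-tree $\mc P_F$ with vertex set $\mc Y\sqcup G$, on which $G$ acts, and a constant $C_F$ with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The distance from $U$ to $V$ in $\mc P_F$ is at most $1+|\{Y\neq U,V: d_Y(U,V)>F\}|$.
\item\label{P2} If $U$ and $V$ are joined in $\mc P_F$ by a geodesic avoiding $Y$, or by a path avoiding the $2$-neighbourhood of $Y$, then $d_Y(U,V)\leq C_F$.
\end{enumerate}
\end{thm}

\begin{prop}[Shortening, {\cite[Proposition 3.2]{CM}}]\label{prop:shortening}
There is a universal constant $\Lambda_0$ such that the following holds for every family $(R_Y)$ as in Theorem \ref{intro:main} with $\Lambda\geq\Lambda_0$. If $x,y\in G$ have the same image in $\bar G$, then $(x,y)$ can be turned into $(x,x)$ by finitely many moves of the form
\[
(x,z)\mapsto(x,rz),\qquad\text{where } r\in R_Y\text{ and } d_Y(x,z)>\Lambda\theta/10.
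\]
\end{prop}

To obtain this from \cite{CM}, put $R_x=\{1\}$ for $x\in G$ and divide all the functions $d_Y$ by $\theta$. The projection constant becomes $4$, so the threshold in \cite{CM} is universal, and the family is $\Lambda$-spinning. If $z=hx\neq x$ with $h$ in the kernel, the cited proposition gives a vertex $v$ and $r\in R_v$ such that $rh$ has smaller complexity than $h$, and either $v\in\{x,z\}$ or the rescaled $d_v(x,z)$ exceeds $\Lambda/10$. The first option cannot occur because $R_x$ and $R_z$ are trivial. Complexities are well-ordered, so the process ends.

\section{Construction - the normal form}\label{sec:construction}

In this section we prove Theorem \ref{intro:main}. We define routes, show that they follow segments, and then use this to modify and compare them.

\textbf{Notation:} Let $\mc Y$, $(R_Y)$ and $\bar G$ be as in Theorem \ref{intro:main}. We use constants
\[
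\theta\ll K_1\ll K_2\ll K_3\ll K_4\ll K_5\ll\Lambda\theta .
\]
Each is a sufficiently large integer multiple of the previous one, and the multiples depend only on $k$. In particular $\Lambda$ depends only on $k$. The constants implicit in $O(\cdot)$ do not depend on these multiples.

\subsection{Routes}

\begin{defn}[Route]
A \emph{route} from $x$ to $y$ is a sequence $\sigma=(\sigma_0,Y_1,\sigma_1,\dots,Y_m,\sigma_m)$, with $m\geq0$, of segments $\sigma_i$ and sets $Y_i\in\mc Y$ such that
\begin{enumerate}
\item $\sigma_0^-=x$, $\sigma_m^+=y$ and $Y_i\neq Y_{i+1}$,
\item $\sigma_{i-1}$ is in $Y_i$ exactly at its last time, and $\sigma_i$ is in $Y_i$ exactly at its first time.
\end{enumerate}
We call the $\sigma_i$ its \emph{legs}, and say that $\sigma$ \emph{jumps} $Y_i$ from $p_i=\sigma_{i-1}^+$ to $q_i=\sigma_i^-$. The \emph{width} of this jump is $d(p_i,R_{Y_i}q_i)$. The \emph{depth} of $\sigma$ is the maximum of $|I_Z(\sigma_i)|$ over all $i$ and $Z\in\mc Y$. Its \emph{cost} is $\sum_i|\sigma_i|+mK_3$.
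\end{defn}

\begin{defn}
A route is \emph{admissible} if its widths are at least $K_1$ and its depth is at most $K_5$. It is \emph{tame} if its widths are at least $K_2$ and its depth is at most $K_4$.
\end{defn}

To \emph{bend} a route by $r\in R_{Y_i}$ is to translate everything after $Y_i$ by $r$. The result is a route with the same widths, depth and cost, and with the same image in $\bar G$.

The \emph{type} of a jump is the $G$-orbit of the triple $(Y_i,p_i,R_{Y_i}q_i)$. There are finitely many types. The type determines the width, the sets $p_i^{-1}Y_i$ and $q_i^{-1}Y_i$, and the image of $p_i^{-1}q_i$ in $\bar G$. Our alphabet for $\bar G$ consists of $A$, one letter for each type, which represents this image, and a letter $e$ representing $1$. The \emph{word} of a route is
\[
u_0\,j_1e^{K_3-1}\,u_1\cdots j_me^{K_3-1}\,u_m,
\]
where $u_i$ is the label of $\sigma_i$ and $j_i$ is the type of the $i$-th jump. Its length is the cost of the route. The \emph{image} of a route from $x$ is the path in $\bar G$ which starts at the image of $x$ and is labelled by this word.

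A word is admissible, or tame, if it is the word of such a route. An admissible word is \emph{cheapest} if no shorter admissible word represents the same element of $\bar G$. We will show that the cheapest words form a biautomatic structure.

\begin{lemma}\label{lem:regular}
The admissible words form a regular language, and so do the tame words.
\end{lemma}

\begin{proof}
The subwords of words of $L$ form a regular language $L'$. Let $\mc Y_1$ be the finite set of members of $\mc Y$ containing $1$. Let $Y\in\mc Y_1$ and let $U\subset Y$ be $\Stab(Y)$-invariant. By \ref{C2}, a segment from $1$ to $U$ stays in $\mc N_\theta(Y)$, and $\Stab(Y)\backslash\mc N_\theta(Y)$ is a finite labelled graph. Hence the words of $L'$ representing elements of $U$ form a regular language. This applies to $U=Y$ and to $U(Y,Y')=\{g: gY'=Y\}$ for $Y'\in\mc Y_1$.

Let $X_i=p_i^{-1}Y_i$ and $X_i'=q_i^{-1}Y_i$ be the members of $\mc Y_1$ determined by the letter $j_i$. A word of the displayed form is the word of a route of depth at most $K$ exactly when
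\begin{itemize}
\item each $u_i$ lies in $L'$ and has no subword longer than $K$ representing an element of $\bigcup\mc Y_1$,
\item no non-empty prefix of $u_i$ represents an element of $X_i'$,
\item no non-empty suffix of $u_{i-1}$ represents an element of $U(Y,X_i)$ for some $Y\in\mc Y_1$,
\item $u_i$ does not represent an element of $U(X_i',X_{i+1})$.
\end{itemize}
These are regular conditions on each $u_i$ which depend only on the adjacent types. A lower bound on widths merely excludes some letters.
\end{proof}

\subsection{Routes along a segment}
Let $\alpha$ be a segment. We call $Y\in\mc Y$ \emph{long} if $|I_Y|$ is more than twice the bound in Lemma \ref{lem:basic}(b). The interval of a long set is not contained in the interval of any other member of $\mc Y$. So the long sets are linearly ordered by setting $Y<Z$ if $s_Y<s_Z$, or equivalently $t_Y<t_Z$. In this case $t_Y\leq s_Z+O(\theta)$. For a list $Y_1<\dots<Y_m$ we put $t_{Y_0}=0$ and $s_{Y_{m+1}}=|\alpha|$.

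A route is \emph{near} $\alpha$ if it is admissible and its endpoints are within distance $1$ of the respective endpoints of $\alpha$.

\begin{lemma}[Shadowing]\label{lem:shadow}
Let $\sigma=(\sigma_0,Y_1,\dots,Y_m,\sigma_m)$ be a route near $\alpha$.
\begin{enumerate}[label=(\alph*)]
\item The sets $Y_i$ are long, $Y_1<\dots<Y_m$, $p_i\approx\alpha(s_{Y_i})$ and $q_i\approx\alpha(t_{Y_i})$.
\item The leg $\sigma_i$ is $O(\theta)$-close to $\alpha[t_{Y_i},s_{Y_{i+1}}]$.
\item If $\sigma$ does not jump $Z\in\mc Y$, then $|I_Z(\alpha)|=O(\depth(\sigma)+\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ and $Y_{m+1}$ be the endpoints of $\sigma$. By \ref{C2} applied to the legs, $\pi_{Y_i}(Y_{i-1})$ contains a point within $\theta$ of $p_i$, and $\pi_{Y_i}(Y_{i+1})$ contains a point within $\theta$ of $q_i$. As $d(p_i,q_i)\geq K_1$, the sequence $(Y_i)$ is a chain. Lemmas \ref{lem:chain} and \ref{lem:basic}(a) give $\pi_{Y_i}(\alpha^-)\approx p_i$ and $\pi_{Y_i}(\alpha^+)\approx q_i$. Hence $Y_i$ is long, and \ref{C2} locates $p_i$ and $q_i$.

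For $1\leq i<m$, the part of $\alpha$ after time $t_{Y_i}$ starts in $Y_i$. Its endpoints thus project to $Y_{i+1}$ within $O(\theta)$ of $p_{i+1}$ and $q_{i+1}$, which forces $t_{Y_{i+1}}>t_{Y_i}$. This proves (a), and (b) follows from Lemma \ref{lem:segments}.

For (c), the interval $I_Z$ contains no $I_{Y_i}$ and overlaps each of them in length $O(\theta)$. After removing $O(\theta)$ from both of its ends, either nothing is left or we have an interval $[a,b]$ inside some $[t_{Y_i},s_{Y_{i+1}}]$. By (b), the leg $\sigma_i$ has a subsegment whose endpoints are within $O(\theta)$ of $\alpha(a)$ and $\alpha(b)$. These two points lie in $\mc N_\theta(Z)$, so Lemma \ref{lem:basic}(a) gives
\[
\depth(\sigma)\geq d(\alpha(a),\alpha(b))-O(\theta)\geq(b-a)/k-O(\theta).\qedhere
\]
\end{proof}

Conversely, we can build routes out of $\alpha$. For long sets $Y<Z$, the \emph{bridge} from $Y$ to $Z$ is $\alpha[t_Y,s]$, where $s$ is the first time not before $t_Y$ at which $\alpha$ is in $Z$. We have $s=s_Z+O(\theta)$. This is clear if $t_Y\leq s_Z$. Otherwise $t_Y-s_Z=O(\theta)$ and $\alpha(t_Y)\in\mc N_\theta(Z)$, so $\alpha(s)\approx\pi_Z(\alpha(t_Y))\approx\alpha(t_Y)$ and $s-t_Y=O(\theta)$. The bridges from $\alpha^-$ to $Z$, from $Y$ to $\alpha^+$, and from $\alpha^-$ to $\alpha^+$ are $\alpha[0,s_Z]$, $\alpha[t_Y,|\alpha|]$ and $\alpha$.

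\begin{lemma}[Assembly]\label{lem:assembly}
Let $Y_1<\dots<Y_m$ be long sets, each jumped with width at least $K_2$ by some route near $\alpha$. Suppose that $|I_Z(\alpha)|\leq K_5$ for every other $Z\in\mc Y$. Put $Y_0=\alpha^-$ and $Y_{m+1}=\alpha^+$. For each $i$, let $\sigma_i$ be the bridge from $Y_i$ to $Y_{i+1}$, or a leg of a route near $\alpha$ which runs in that route from $Y_i$ to $Y_{i+1}$. Then $(\sigma_0,Y_1,\dots,Y_m,\sigma_m)$ is an admissible route from $\alpha^-$ to $\alpha^+$.
\end{lemma}

\begin{proof}
It is a route by construction. By Lemma \ref{lem:shadow}(a), the ends of its jump across $Y_i$ are within $O(\theta)$ of the ends of a jump of width at least $K_2$. So its widths are at least $K_2-O(\theta)\geq K_1$. Legs of admissible routes satisfy the depth bound. A bridge $\beta$ satisfies $|I_{Y_j}(\beta)|=O(\theta)$ for $1\leq j\leq m$, and $|I_Z(\beta)|\leq|I_Z(\alpha)|\leq K_5$ for all other $Z$.
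\end{proof}

\begin{prop}\label{prop:tame}
Cheapest words are tame, and every element of $\bar G$ is represented by a cheapest word.
\end{prop}

\begin{proof}
Let $\sigma$ be an admissible route whose word is cheapest. Suppose that $|I_Z(\sigma_i)|>K_4$ for some leg $\sigma_i$ and some $Z$. Then $Z\neq Y_i,Y_{i+1}$. Replace the part of $\sigma_i$ between its first point $p$ and its last point $q$ in $Z$ by a jump. We have $K_4/k-1\leq d(p,q)\leq K_5$. Since $\Lambda\theta>2K_5$, the width of the new jump equals $d(p,q)$, which is at least $K_1$. The new route is admissible, and it is cheaper because $K_4>K_3$. This contradiction shows that $\depth(\sigma)\leq K_4$.

Now bend $\sigma$ so that $d(p_i,q_i)$ equals the width of the $i$-th jump for all $i$. Let $\alpha$ be a segment with the same endpoints. Call a jump narrow if its width is less than $K_2$. By Lemma \ref{lem:shadow}, we have $|I_Z(\alpha)|=O(K_2)$ if $Z$ carries a narrow jump, and $|I_Z(\alpha)|=O(K_4)$ if $Z$ is not jumped.

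By Lemma \ref{lem:assembly}, we get an admissible route by replacing every maximal run of narrow jumps, together with the legs adjacent to them, by a bridge. Consider a run of $j$ jumps. By Lemma \ref{lem:shadow}(b), the bridge exceeds the total length of the $j+1$ legs by at most $j\cdot O(K_2)$. Removing the jumps saves $jK_3$, which is more. Hence there are no narrow jumps and $\sigma$ is tame.

For the second statement it suffices to find an admissible word for each element, which we do by induction on word length. The empty word represents $1$. Suppose that $\bar g$ has an admissible word, and hence a cheapest one. This is the word of a tame route $\sigma$ from $1$ to some $y$. Let $a\in A$ and let $\alpha$ be a segment from $1$ to $ya$. By Lemmas \ref{lem:shadow} and \ref{lem:assembly}, joining the sets jumped by $\sigma$ with bridges of $\alpha$ gives an admissible route for $\bar g\bar a$.
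\end{proof}

\subsection{Comparing routes}
We give $\bar G$ the word metric with respect to the image of $A$.

\begin{lemma}[Lifting]\label{lem:lift}
Let $w,w'$ be paths in $\bar G$ labelled by admissible words, whose initial points are at distance at most $1$ and whose terminal points are at distance at most $1$. Then $w$ and $w'$ are the images of two admissible routes whose endpoints satisfy the same bounds in $G$.
\end{lemma}

\begin{proof}
Choose routes $\sigma$ from $x$ to $y$ and $\sigma'$ from $x'$ to $y'$ with these images and with $d(x,x')\leq1$. There is $b\in A\cup\{1\}$ such that $y$ and $y'b$ have the same image in $\bar G$. We induct on the least number of moves needed for $(y,y'b)$ in Proposition \ref{prop:shortening}. This number is invariant under translating the pair. If it is zero we are done.

Otherwise let the first move be given by $r\in R_Z$. Since $d_Z(y,y'b)>\Lambda\theta/10$, one of $d_Z(x,y)$ and $d_Z(x',y')$ is at least $\Lambda\theta/20-O(\theta)$. As $\Lambda\theta\gg K_5$, Lemmas \ref{lem:basic}(a) and \ref{lem:shadow}(c) show that the corresponding route jumps $Z$. If it is $\sigma'$, bend it by $r$, which replaces the pair by $(y,ry'b)$. If it is $\sigma$, bend it by $r^{-1}$, which replaces the pair by a translate of $(y,ry'b)$. In either case fewer moves are needed.
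\end{proof}

From now on in this section, constants may depend on all the data, including $\mc Y$ and $(R_Y)$. In particular a jump takes bounded time and covers a bounded distance in $\bar G$. We write $u\sim v$ for paths in $\bar G$ which are close up to such a constant. We allow ourselves to concatenate paths across a gap of bounded size.

\begin{lemma}[Splicing]\label{lem:splice}
There is a constant $E$ such that the following holds. Let $w,w'$ be as in Lemma \ref{lem:lift} and labelled by tame words. Then there are times $0=a_0\leq\dots\leq a_{l+1}=|w|$ and $0=b_0\leq\dots\leq b_{l+1}=|w'|$ such that
\begin{enumerate}[label=(\alph*)]
\item $w[a_j,a_{j+1}]$ and $w'[b_j,b_{j+1}]$ are $E$-close for $0\leq j\leq l$,
\item for $0\leq j\leq l+1$, some path with an admissible label and the same endpoints as $w$ is $E$-close to the concatenation of $w'[0,b_j]$ and $w[a_j,|w|]$,
\item statement (b) also holds with the roles of $w$ and $w'$ exchanged.
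\end{enumerate}
\end{lemma}

\begin{proof}
Lift $w,w'$ to routes $\sigma,\sigma'$ by Lemma \ref{lem:lift}. They are tame, because widths and depth are determined by the word. Let $\alpha$ be a segment with the endpoints of $\sigma$, so that both routes are near $\alpha$. Let $Z_1<\dots<Z_l$ be the sets jumped by at least one of them.

If $\sigma$ jumps $Z_j$, let $a_j$ be the time at which $w$ starts this jump. Otherwise, let $\sigma_i$ be the leg for which $Z_j$ lies between $Y_i$ and $Y_{i+1}$ in the order. Then let $a_j$ be the time at which $w$ has run through $s_{Z_j}-t_{Y_i}$ edges of $\sigma_i$, this number being truncated to $[0,|\sigma_i|]$. Define $b_j$ in the same way using $\sigma'$.

If $\sigma$ does not jump $Z_j$, then $|I_{Z_j}(\alpha)|=O(K_4)$. So in all cases Lemma \ref{lem:shadow}(b) shows that $w[a_j,a_{j+1}]$ is close to the image of $\alpha[t_{Z_j},s_{Z_{j+1}}]$. The same is true of $w'[b_j,b_{j+1}]$, which proves (a).

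For (b) with $j=0$ take $w$ itself. For $j\geq1$, list the sets $Z_i$ with $i<j$ which are jumped by $\sigma'$, followed by the sets $Z_i$ with $i\geq j$ which are jumped by $\sigma$. A set $Z$ not on this list is not jumped by at least one of the two tame routes, so $|I_Z(\alpha)|=O(K_4)\leq K_5$. Apply Lemma \ref{lem:assembly}. Use a bridge for the first leg and for the leg joining the two parts of the list; if a part is empty, the latter bridge starts at $\alpha^-$ or ends at $\alpha^+$. Elsewhere use the legs of $\sigma'$ in the first part and those of $\sigma$ in the second.

Cut the joining bridge at time $s_{Z_j}$, up to a bounded error. By Lemma \ref{lem:shadow}(b), the image $v$ of the new route is then divided into paths $v_1\sim w'[0,b_j]$ and $v_2\sim w[a_j,|w|]$. The constants are uniform because at most two legs are new. This proves (b).

Finally, replace $\alpha$ by a segment with the endpoints of $\sigma'$. By Lemmas \ref{lem:segments} and \ref{lem:shadow}(a), this changes each $s_{Z_j}$ and $t_{Z_j}$ by $O(\theta)$. It therefore preserves the order of the $Z_j$ and changes the times $a_j,b_j$ by a bounded amount. So (c) follows by symmetry.
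\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Let $\bar L$ be the set of cheapest words. It maps onto $\bar G$ and consists of tame words, by Proposition \ref{prop:tame}.

In the situation of Lemma \ref{lem:splice}, put $\Delta_j=a_j-b_j$. Then $\Delta_0=0$ and $|\Delta_{j+1}-\Delta_j|\leq E$. The path in (b) has length at most $|w|-\Delta_j+E$. Hence $\Delta_j\leq E$ for all $j$ if the label of $w$ is cheapest. Likewise $\Delta_j\geq-E$ for all $j$ if the label of $w'$ is cheapest. Moreover, by (a),
\begin{equation}\label{eq:sync}
w[0,a_J]\sim w'[0,b_J]\quad\text{whenever } |\Delta_j|\leq2E\text{ for all } j\leq J.
\end{equation}
In particular $w\sim w'$ if both labels are cheapest. Every letter of our alphabet represents a bounded product of elements of $A$, so $\bar L$ has the two-sided fellow traveller property.

It remains to show that $\bar L$ is regular. Let $w$ have a label which is tame but not cheapest, and let $w'$ be a path with the same endpoints and a cheapest label. Then $\Delta_j\geq-E$ for all $j$. If also $\Delta_j\leq E$ for all $j$, then $w'\sim w$. Otherwise let $J$ be minimal with $\Delta_J>E$, so that $\Delta_J\leq2E$. The path $v$ given by (b) for $J$ is shorter than $w$, and $v\sim w$ by \eqref{eq:sync}.

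So there is a constant $E'$ with the following property. A tame word fails to be cheapest if and only if some shorter admissible word represents the same element and labels an $E'$-close path from $1$. Such pairs of words are recognised by a synchronous two-tape automaton. It runs the automata of Lemma \ref{lem:regular} and records the difference of the two paths, an element of the $E'$-ball of $\bar G$. Projecting to the first tape shows that the tame words which are not cheapest form a regular language. Hence $\bar L$ is regular.
\end{proof}

\section{Morse and random relators}\label{sec:relators}

We now verify the hypotheses of Theorem \ref{intro:main} for the two kinds of relators in the introduction.

\subsection{Morse relators}

\begin{proof}[Proof of Theorem \ref{intro:morse}]
Let $\rho,\theta_M$ be as in Proposition \ref{prop:morse}, and put $R=\rho+\theta_M$ and $\lambda=1/(2Q\Lambda)$. Let $Y_i=\mc N_\rho(\gamma_i)$. The small cancellation condition implies that $\Stab(Y_i)=\langle r_i\rangle$. By \eqref{eq:overlap}, the translates of the $Y_i$ form a $\theta$-system with $\theta=\lceil2\theta_M+\lambda n\rceil$. Non-trivial powers of $r_i$ move each point of $Y_i$ by at least $n/Q-Q-2\rho$. This exceeds $\Lambda\theta$ if $n_0$ is large. Apply Theorem \ref{intro:main} with $R_Y=\Stab(Y)$.
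\end{proof}

\subsection{Markers}
\textbf{Notation:} For the rest of the paper, $G$ and $\mu$ are as in Theorem \ref{intro:random}. Constants, including those implicit in $O(\cdot)$, may depend on $G$, $L$ and $\mu$, but not on $n$ or on the parameter $\varepsilon$ introduced below.

We may assume that $G$ has no non-trivial finite normal subgroup. Indeed, $G$ has a maximal finite normal subgroup \cite{DGO}, and the quotient by it is acylindrically hyperbolic \cite[Lemma 5.10]{Hull}. Biautomaticity passes in both directions through a surjection with finite kernel. In one direction we use the same language. In the other we lift the letters and append one letter from the kernel to each word. We take $A$ to be the support of $\mu$.

The group $G$ has an infinite, virtually cyclic, proper, hyperbolically embedded subgroup $H$ \cite{DGO,Osin}. It is Morse \cite{Sisto:quasiconvex} and almost malnormal \cite[Proposition 4.33]{DGO}. Almost malnormality bounds $\diam(\mc N_s(H)\cap\mc N_s(gH))$ in terms of $s$, uniformly over $g\notin H$. By Proposition \ref{prop:morse} and \eqref{eq:overlap}, the translates of a neighbourhood of $H$ form a $\theta_0$-system $\mc Z$ for some $\theta_0$. We call its members \emph{markers}, and from now on $\mc P_F$ refers to this system.

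\begin{lemma}\label{lem:progress}
Let $(w_l)$ be the random walk with law $\mu$. For every large $F$ there is $c>0$ such that, for all large $l$, with probability at least $1-e^{-cl}$ the distance from $1$ to $w_l$ in $\mc P_F$ is at least $cl$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{MT}, this estimate holds for every finitely supported generating measure on a group acting on a separable hyperbolic space with two independent loxodromic elements. We find two such elements.

Let $Z$ be the marker stabilised by $H$, let $t\in H$ have infinite order and let $g\notin H$. For $h=t^ag$, the quantity $d_Z(h^{-1}Z,hZ)=d_Z(g^{-1}Z,t^agZ)$ tends to infinity with $a$. For large $a$, Lemma \ref{lem:chain} and \ref{P2} show that a geodesic from $Z$ to $h^iZ$ passes through all the distinct vertices $h^jZ$ in between. So $h$ is loxodromic. The projections $\pi_Z(h^iZ)$, for $i\neq0$, lie in a bounded set. Hence for large $b$, every geodesic from $h^iZ$ to $t^bh^jZ$ with $i,j\neq0$ passes through $Z$. Thus $h$ and $t^bht^{-b}$ are independent.
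\end{proof}

The next lemma shows that the contraction constant along a chain of markers is at most linear in the gaps between them.

\begin{lemma}\label{lem:markers}
There is a constant $F_0>20\theta_0$ such that the following holds. Let $(Z_j)_{j\in\Z}$ be a chain of markers with $d_{Z_j}(Z_{j-1},Z_{j+1})\geq F_0$. Let $z_j\in\pi_{Z_j}(Z_{j-1})$ and suppose that $d(z_j,z_{j+1})\leq D$ for all $j$, where $D\geq1$. There is a map $J:G\to\Z$, determined by the chain, such that
\begin{enumerate}[label=(\alph*)]
\item a segment $\alpha$ passes within $5\theta_0$ of $z_j$ for every $j$ strictly between $J(\alpha^-)$ and $J(\alpha^+)$,
\item $|J(y)-j|\leq1$ whenever $d(y,z_j)\leq5\theta_0$,
\item the set $Y=\mc N_{5\theta_0}(\{z_j\}_{j\in\Z})$ with the map $\pi_Y(x)=z_{J(x)}$ is $O(D)$-contracting,
\item $\diam\pi_Y(Z)\leq2D$ for every marker $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $x$ is \emph{behind} $Z_j$ if $d_{Z_j}(x,Z_{j-1})\leq4\theta_0$, and \emph{ahead} of $Z_j$ if $d_{Z_j}(x,Z_{j+1})\leq4\theta_0$. These options exclude each other. By Lemma \ref{lem:basic}(c), a point which is not behind $Z_j$ is ahead of $Z_{j-1}$. No point $x$ is behind all the $Z_j$, or ahead of all of them. Otherwise Lemma \ref{lem:chain} would give infinitely many markers $Z_j$ with $d_{Z_j}(x,Z_0)>4\theta_0$.

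Let $J(x)$ be the largest $j$ such that $x$ is not behind $Z_j$. Then $x$ is behind $Z_j$ for $j>J(x)$ and ahead of $Z_j$ for $j<J(x)$. Part (a) now follows from \ref{C1} and \ref{C2} for $Z_j$. If $d(y,z_j)\leq5\theta_0$, then $d_{Z_{j\pm1}}(y,Z_j)$ is bounded by Lemma \ref{lem:basic}(a). For large $F_0$, the point $y$ is thus neither ahead of $Z_{j+1}$ nor behind $Z_{j-1}$. This is (b).

By (a) and (b), a segment $\beta$ which has no interior point in $Y$ satisfies $|J(\beta^-)-J(\beta^+)|\leq3$, and hence $d_Y(\beta^-,\beta^+)\leq3D$. By (b), we also have $d(y,\pi_Y(y))\leq D+5\theta_0$ for $y\in Y$. This gives \ref{C1} and the first two claims of \ref{C2}. It also shows that consecutive visits of a segment to $Y$ are at distance $O(D)$. The last claim of \ref{C2} then follows from Lemma \ref{lem:segments}.

Finally, if $z,z'\in Z$ and $j$ is strictly between $J(z)$ and $J(z')$, then $d_{Z_j}(z,z')>\theta_0$ and so $Z_j=Z$. There is at most one such $j$, which proves (d).
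\end{proof}

\subsection{Random relators}
Fix a small $\varepsilon>0$ and put $m=\lceil\varepsilon n\rceil$. An event holds \emph{with overwhelming probability} if it fails with probability at most $e^{-\kappa n}$ for all large $n$, where $\kappa>0$ may depend on $\varepsilon$.

Write a random relator as $r=g_1\cdots g_n$, with independent increments $g_i$ of law $\mu$ indexed modulo $n$. Its \emph{path} $\gamma:\Z\to G$ is defined by $\gamma(0)=1$ and $\gamma(i)=\gamma(i-1)g_i$, so that $\gamma(i+n)=r\gamma(i)$. A \emph{window} is a string of $l\leq n$ cyclically consecutive increments. Its product has law $\mu^{*l}$.

\begin{prop}\label{prop:axis}
There is $c>0$ such that the following holds with overwhelming probability for each small enough $\varepsilon$. There are a chain $(Z_j)$ and points $z_j$ as in Lemma \ref{lem:markers}, both shifted by $r$, and an increasing sequence of times $\tau_j$, with
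\[
\tau_{j+1}-\tau_j=O(m)\qquad\text{and}\qquad d(z_j,\gamma(\tau_j))=O(m).
\]
Moreover, for all $i,i'\in\Z$,
\begin{equation}\label{eq:speed}
d(\gamma(i),\gamma(i'))\geq c\min\{|i-i'|,n\}-O(m).
\end{equation}
\end{prop}

\begin{proof}
Choose $F$ so large that adjacent points of $G$ are adjacent in $\mc P_F$, which is possible by \ref{P1}. Let $F'=F+F_0+2C_F+2\theta_0$. By Lemma \ref{lem:progress} and a union bound over windows, the following holds with overwhelming probability.
\begin{equation}\label{eq:progress}
\text{If } m\leq|i-i'|\leq n,\text{ then }\gamma(i),\gamma(i')\text{ are at distance at least } c|i-i'|\text{ in }\mc P_F\text{ and in }\mc P_{F'}.
\end{equation}
Let $b$ be a large constant integer. Choose times $\tau_j$ which are invariant as a set under adding $n$ and have gaps between $(b+4)m$ and $2(b+4)m$. Put $x_j=\gamma(\tau_j-m)$ and $y_j=\gamma(\tau_j+(b+1)m)$.

By \ref{P1} and \eqref{eq:progress}, at least $cbm-1$ markers $Z$ satisfy $d_Z(\gamma(\tau_j),\gamma(\tau_j+bm))>F'$. A marker with $d_Z(x_j,\gamma(\tau_j))>\theta_0$ or $d_Z(\gamma(\tau_j+bm),y_j)>\theta_0$ meets one of two fixed segments of length at most $k(m+1)$. There are $O(m)$ such markers, with a constant independent of $b$. So if $b$ is large, there is a marker $Z_j$ of the first kind and not of the second. It satisfies $d_{Z_j}(x_j,y_j)>F'-2\theta_0$. We make this choice over one period and extend it using $r$.

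By \ref{P2}, there is $t_j\in[\tau_j,\tau_j+bm]$ such that $\gamma(t_j)$ is within distance $2$ of $Z_j$ in $\mc P_F$. Consider the path in $\mc P_F$ which follows $\gamma$ from $y_j$ to $\gamma(t_{j+1})$ and then reaches $Z_{j+1}$ in at most two steps. By \eqref{eq:progress}, it stays at distance at least $cm-4>2$ from $Z_j$. Hence $Z_{j+1}\neq Z_j$ and $d_{Z_j}(y_j,Z_{j+1})\leq C_F$. In the same way $d_{Z_j}(x_j,Z_{j-1})\leq C_F$. Therefore $d_{Z_j}(Z_{j-1},Z_{j+1})\geq F_0$.

Choose $z_j\in\pi_{Z_j}(Z_{j-1})$ periodically. It is within $C_F+\theta_0$ of a segment from $x_j$ to $y_j$, and hence within $O(m)$ of $\gamma(\tau_j)$.

For $|i-i'|\leq n$, inequality \eqref{eq:speed} follows from \eqref{eq:progress}. Suppose that $i'>i+n$, and choose $\tau_j,\tau_{j''},\tau_{j'}$ within $O(m)$ of $i$, $i+n/2$ and $i'$. By Lemma \ref{lem:markers}(a) and (b), a segment from $z_j$ to $z_{j'}$ passes within $5\theta_0$ of $z_{j''}$. Its length is thus at least $cn/2-O(m)$. Lemma \ref{lem:segments} now gives \eqref{eq:speed} with $c/(2k)$ in place of $c$.
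\end{proof}

When the conclusion of Proposition \ref{prop:axis} holds, we write $Y_r$ for the set given by Lemma \ref{lem:markers}. It is $O(m)$-contracting and at Hausdorff distance $O(m)$ from $\gamma$. The group $\langle r\rangle$ acts on it with finitely many orbits and commutes with its projection.

To bound overlaps we need two estimates. The group $G$ is non-amenable. As it has no non-trivial finite normal subgroup, it is also not inner amenable \cite[Theorem 2.35]{DGO}. So neither the regular representation nor the conjugation representation on $\ell^2(G\setminus\{1\})$ has almost invariant vectors. The two Markov operators of $\mu$ are self-adjoint with non-negative entries, so both have norm at most some $\xi<1$. Hence, for all $l$ and $b,b'\in G$,
\begin{equation}\label{eq:spectral}
\mathbb P(w_l=b)\leq\xi^l,\qquad\text{and}\qquad\mathbb P(w_l^{-1}bw_l=b')\leq\xi^l\quad\text{if } b\neq1.
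\end{equation}
Fix an integer $S$ such that $|B_s|^2\xi^{Ss}\leq e^{-s}$ for all $s\geq1$.

\begin{prop}\label{prop:pieces}
There is $\ell=O(m)$ such that the following holds for each small enough $\varepsilon$. Let $r,r'$ be two independent random relators, or the same random relator. With overwhelming probability, $\diam\pi_{Y_r}(gY_{r'})\leq2\ell$ for all $g\in G$, except for $g\in\langle r\rangle$ when the relators are the same.
\end{prop}

\begin{proof}
Assume that Proposition \ref{prop:axis} holds for both relators, and let $\gamma,\gamma'$ be their paths. Let $\ell$ be a large multiple of $m$, to be fixed below. Suppose that two points of $gY_{r'}$ have projections to $Y_r$ more than $2\ell$ apart. A segment between them stays within $O(m)$ of $g\gamma'$, by \ref{C2}. By Lemma \ref{lem:markers}(a), it passes near all the points $z_j$ whose times $\tau_j$ lie in some interval of length $2\ell-O(m)$.

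So there are an integer $D=O(m)$, with $D\geq m$ and independent of $\ell$, an interval $I=[i_0,i_0+\ell]$ of integers and a map $\phi:I\to\Z$ such that
\begin{equation}\label{eq:match}
d(\gamma(i),g\gamma'(\phi(i)))\leq D\qquad\text{for all } i\in I.
\end{equation}
If $\varepsilon$ is small in terms of $\ell/m$, then \eqref{eq:speed} gives
\begin{equation}\label{eq:phi}
|\phi(i)-\phi(i')|\leq C(|i-i'|+m)
\end{equation}
on $I$, with a constant integer $C$ independent of $\ell$. Put $T=SD$ and $D'=T+C(T+m)$, and choose $\ell\geq T+S(D+D')$.

There are at most $2n^2$ non-empty windows. By \eqref{eq:spectral} and a union bound, both of the following hold with overwhelming probability.
\begin{enumerate}[label=(\roman*)]
\item Let $u$ be the product of a window of $r$ of length $T$. Let $v$ be the product of a possibly empty window of $r'$ sharing no increment with it. Then $u\notin B_Dv^{\pm1}B_D$.
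\item If $u$ is the product of a window of $r$ of length $\ell-T$ and $b\in B_{D+D'}\setminus\{1\}$, then $u^{-1}bu\notin B_{D+D'}$.
\end{enumerate}
If the relators are independent, then \eqref{eq:match} at times $i_0$ and $i_0+T$ contradicts (i).

Suppose that they are the same. Let $i_1=i_0+\ell-T$ and $i\in\{i_0,i_1\}$. By \eqref{eq:match} and (i), the window from $i$ to $i+T$ shares an increment with the window between $\phi(i)$ and $\phi(i+T)$. By \eqref{eq:phi}, the number $\phi(i)-i$ is therefore within $D'$ of a multiple of $n$. For small $\varepsilon$, \eqref{eq:phi} also shows that this is the same multiple $an$ for $i_0$ and $i_1$. Consequently
\[
\gamma(i_0)^{-1}gr^a\gamma(i_0)\qquad\text{and}\qquad\gamma(i_1)^{-1}gr^a\gamma(i_1)
\]
both lie in $B_{D+D'}$. They are conjugate by the product of the window from $i_0$ to $i_1$. By (ii) they are trivial, so $g\in\langle r\rangle$.
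\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:random}]
Suppose that the conclusions of Propositions \ref{prop:axis} and \ref{prop:pieces} hold for all the relators and all pairs of them. The projection of $Y_{r_i}$ to itself is unbounded. So the sets $Y_{r_i}$ lie in distinct orbits and $\Stab(Y_{r_i})=\langle r_i\rangle$. Their translates form a $\theta$-system $\mc Y$ with $\theta=O(\varepsilon n)$. By Lemma \ref{lem:markers}(d), we may also assume that $\diam\pi_Y(Z)\leq\theta$ for all $Y\in\mc Y$ and all markers $Z$.

By \eqref{eq:speed}, non-trivial powers of $r_i$ move every point of $Y_{r_i}$ by at least $cn-O(\varepsilon n)$. None of these constants depends on $\varepsilon$, and $\Lambda$ does not depend on $\mc Y$. We can therefore fix $\varepsilon$ so small that this displacement is at least $\Lambda\theta$. Theorem \ref{intro:main}, with $R_Y=\Stab(Y)$, shows that $G/\nc{r_1,\dots,r_N}$ is biautomatic. No move of Proposition \ref{prop:shortening} applies to a pair of points in the same marker. So markers inject into the quotient, which is thus infinite.

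For this $\varepsilon$ there is $\kappa>0$ such that, for large $n$, our assumptions fail with probability at most $N^2e^{-\kappa n}$. The theorem follows with $\delta=\kappa/3$.
\end{proof}

\end{document}
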